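# String graphs on every surface: a single-exponential bound and NP-completeness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a string graph with $m$ edges on any surface, orientable or not, has a representation with $2^{O(m^5\log m)}$ crossings. The bound does not depend on the surface. Outside the plane, the best previous bound was doubly exponential. It follows that recognizing string graphs on surfaces is in NP, as conjectured by Schaefer, Sedgwick and Štefankovič in 2003, even when the surface is part of the input. The same method shows that solvability of quadratic equations in right-angled Artin groups is in NP.

## 1. Introduction

Let $S$ be a closed connected surface. A *string graph on $S$* is the intersection graph of a finite family of curves in $S$. Given a graph $H$ and a set $R$ of pairs of its edges, a *weak realization* of $(H,R)$ is a drawing of $H$ in which only pairs in $R$ may cross. Puncturing $S$ affects neither notion.

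**Previous results.** In the plane, Kratochvíl and Matoušek [KM] showed that both kinds of drawing can require exponentially many crossings, and Kratochvíl [Kr] proved that recognition is NP-hard. Schaefer and Štefankovič [SS] proved that $m2^m$ crossings suffice for a weak realization with $m$ edges. Schaefer, Sedgwick and Štefankovič [SSS03] used this to place both problems in NP.

The proof in [SS] uses inversion in a circle and is specific to the plane. For other surfaces, [SSS03] used equations in trace monoids (see also [DK]). This gave a polynomial-space algorithm and a bound of $2^{2^{\mathrm{poly}(m)}}$ crossings, and the authors conjectured membership in NP. Karol [Ka] records this bound and this conjecture as the state of the art in late 2025.

Pach and Tóth [PT] proposed another approach, based on finding spirals and folds in complicated drawings. Kynčl, Schaefer, Sedgwick and Štefankovič [KSSS] found a gap in it. They also showed that arbitrarily complicated pairs of curves on the torus can avoid both structures (see also [SSS11]).

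**New results.** All implied constants in this paper are absolute.

**Theorem 1.** *Let $S$ be any closed surface and let $m\ge2$. If $H$ has $m$ edges and $(H,R)$ has a weak realization on $S$, then it has one with $2^{O(m^5\log m)}$ crossings. Every string graph on $S$ with $m$ edges has a representation on $S$ with $2^{O(m^5\log m)}$ crossings.*

**Theorem 2.** *Weak realizability and string graph recognition are in NP when the surface is part of the input. Both are NP-complete on every fixed surface.*

The *right-angled Artin group* $A(\Delta)$ is generated by the vertices of a finite simple graph $\Delta$, subject to the relations that adjacent vertices commute. A system of equations is *quadratic* if each variable occurs at most twice in it. Equations over these groups are decidable [DM], in polynomial space [DL]. For quadratic equations, NP membership was known for free groups [KLMT] and torsion-free hyperbolic groups [KMTV]. To my knowledge it was open for right-angled Artin groups.

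**Theorem 3.** *A solvable quadratic system of length $N\ge 2$ over $A(\Delta)$ has a solution of length $2^{O(N^5\log N)}$. Solvability is in NP when $\Delta$ is part of the input, and it is NP-complete for every fixed nonabelian $A(\Delta)$.*

**Idea of the proof.** Write the curves as paths in a ribbon graph. For each $L$, glue the curves together wherever they agree for $L$ steps. This gives a tower of surfaces, each immersed in the previous one, ending in a disjoint union of strips.

The tower can be arbitrarily tall. We show that, once deep spirals are removed, its topology changes at only polynomially many levels. Between these levels the maps are homeomorphisms, and we replace each long run of them by one homeomorphism of polynomial complexity.

The underlying graphs are Rauzy graphs [Ra], and passing from one to the next is a form of Minc's derivative [Mi]. Section 4 uses Cassaigne's method of counting bispecial factors [Ca]. Removing deep spirals goes back to [PT].

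We use two results beyond standard surface topology.

**Theorem A** (Matoušek, Sedgwick, Tancer, Wagner [MSTW, Theorem 1.2]). *Let $X$ and $X'$ each be a family of at most $k$ disjoint properly embedded arcs in a compact surface, orientable or not. There is a homeomorphism $\varphi$, fixing the boundary pointwise, such that $X$ and $\varphi(X')$ have $O(k^4)$ crossings.*

**Theorem B** (Agol, Hass, Thurston [AHT]). *Given $k$ isometries between subintervals of $\{1,\dots,M\}$, the classes of the equivalence relation they generate can be counted in time polynomial in $k$ and $\log M$. Given also a partition of $\{1,\dots,M\}$ into $k$ intervals, the number of points of each class in each interval can be listed in time polynomial in $k$, $\log M$ and the number of classes.*

## 2. Routes in ribbon graphs

A *ribbon graph* $G$ is a graph with a thickening $\Sigma(G)$. This is a compact surface made of a disc for each vertex and a possibly twisted band for each edge. The *cocore* of a band is an arc across its middle. Vertices of degree one are *terminals*. We place each terminal on $\partial\Sigma(G)$ and fix a local orientation of the surface there. Homotopies of paths fix endpoints.

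A *word* is a directed edge path without backtracking. A *route* is a word joining two distinct terminals, taken up to reversal. Every path between distinct terminals is homotopic to a unique route. We write $|u|$ for the length of $u$, and $u\in a$ if $u$ or its reverse is a subword of the route $a$. The *sign* of a route records whether it carries the chosen orientation at one terminal to the chosen orientation at the other.

The universal cover of a component of $G$ is a plane tree. Two routes *cross* if they have lifts whose four endpoints alternate in the cyclic order around this tree. A route is *simple* if it does not cross itself. A *system* is a family of simple routes whose terminals are all distinct.

We use three standard facts.

**(R1)** Disjoint simple arcs have simple, noncrossing routes. Conversely, a system can be drawn by simple arcs that follow their routes through the bands, so that $a$ and $b$ meet at most $|a||b|$ times, and not at all if they do not cross. To see this, take geodesic representatives of the routes and cocores in a hyperbolic metric with strictly convex boundary. Each intersection comes from two alternating lifts, and such lifts share a vertex.

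**(R2)** Whether two routes cross can be decided in any ribbon subgraph containing both, because alternating lifts meet.

**(R3)** Suppose all degrees are at most three. A nonempty word $u$ with both ends of degree three has four extensions $xuy$ by an edge at each end. Draw a lift of $u$ horizontally. The extension is *straight* if $x,y$ are both the upper choice or both the lower choice, and *diagonal* otherwise. Two routes cross if and only if, for some $u$, one contains one diagonal extension of $u$ and the other contains the other. We then say that they *cross at $u$*.

A *rerouting* of a system $(a_1,\dots,a_m)$ is a system $(a_1',\dots,a_m')$ such that:

- $a_i'$ has the same terminals and sign as $a_i$;
- if $a_i,a_j$ do not cross, then $a_i',a_j'$ do not cross.

Our main technical result is the following.

**Theorem 4.** *Let $\Gamma$ be a ribbon graph with $n\ge2$ edges and all degrees one or three. Every system of $m$ routes in $\Gamma$ has a rerouting whose routes have length $n^{O(m^3n^2)}$.*

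Sections 3–5 prove this. We may assume that $\Gamma$ is connected, and we note that $m\le n$. A rerouting of a rerouting is a rerouting. So **we assume that the given system $\mathcal A$ has minimum total length among its reroutings.**

## 3. Spirals

An *axis of period $q$* is a line $\ell$ in the universal cover of $\Gamma$, together with a deck transformation $g$ that translates $\ell$ by $q>0$ edges and preserves its two sides. Call the sides top and bottom, and number the vertices of $\ell$ consecutively by integers. At each vertex of $\ell$ exactly one edge leaves $\ell$.

Suppose a lift $\alpha$ of a route meets $\ell$. The intersection is an interval, called its *run*, and $\alpha$ exits $\ell$ at both ends of the run. If the exits are on opposite sides, we say that $\alpha$ *traverses* $\ell$, and we put
$$t(\alpha)=(\text{position of the bottom exit})-(\text{position of the top exit}).$$

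**Lemma 5.** *Let $\ell$ be an axis of period $q$, and let $\alpha,\beta$ be lifts of routes $a,b\in\mathcal A$, possibly with $a=b$.*

1. *If the run of $\alpha$ is longer than $q$, then $\alpha$ traverses $\ell$.*
2. *If $a,b$ do not cross and $\alpha,\beta$ both traverse $\ell$, then $|t(\alpha)-t(\beta)|\le q$.*
3. *Every run has length at most $(m+3)q$.*

*Proof.* (1) Let the run be $[s,e]$. If both exits are on one side, then $\alpha$ and $g\alpha$ exit on that side at $s<s+q<e<e+q$. They alternate, although $a$ is simple.

(2) Suppose $t(\alpha)>t(\beta)+q$. Translate $\beta$ by a power of $g$ so that its top exit is between $1$ and $q$ steps after that of $\alpha$. Its bottom exit is then strictly before that of $\alpha$, so the two lifts alternate.

(3) Suppose the run of $\alpha$ is longer than $(m+3)q$. By (1), $\alpha$ traverses $\ell$. The stabilizer of $\ell$ is a cyclic group of translations. None of them exchanges the sides, since that would negate $t(\alpha)$ and contradict (2). So, decreasing $q$ if necessary, we may assume that $g$ generates the stabilizer.

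Distinct translates of $\ell$ share fewer than $q$ edges, because a $q$-periodic word is determined by $q$ consecutive letters. If two translates crossed, both diagonal extensions of their overlap would have length at most $q+1$. Both would then occur in the long run of $a$, and $a$ would not be simple. Hence $\ell/\langle g\rangle$ is homotopic to a simple closed curve $c$. This curve is two-sided because $g$ preserves sides.

Say that a route *meets $c$* if one of its lifts traverses $\ell$. Every other route can be homotoped off $c$. Let $\mathcal B$ consist of the routes reachable from $a$ by a sequence of routes that meet $c$, with consecutive routes not crossing.

By (2), every traversing lift $\beta$ of a route in $\mathcal B$ satisfies $|t(\beta)-t(\alpha)|\le mq$. So these routes wind more than three times around $c$ at every traversal, always in the same sense. The Dehn twist about $c$ in the opposite sense deletes one period from each of these runs. The deleted periods can be chosen disjoint, since runs along different translates of $\ell$ overlap in fewer than $q$ edges.

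Apply this twist to the routes in $\mathcal B$ only. The total length decreases, and terminals, signs and simplicity are preserved. Noncrossing pairs inside $\mathcal B$, or outside $\mathcal B$, remain noncrossing. If $b\in\mathcal B$ and $b'\notin\mathcal B$ do not cross, then $b'$ does not meet $c$. The twist therefore fixes $b'$, and this pair also remains noncrossing. This contradicts minimality. ∎

## 4. There are few critical words

Attach an infinite ray to each terminal of $\Gamma$, and prolong each route along its two rays. Words may now use ray edges. A word containing a ray edge occurs at most once in the whole system.

Let $u\in a$ be nonempty. Its *link* $\Lambda_a(u)$ is the bipartite graph with

- a left vertex $x$ for each extension $xu\in a$,
- a right vertex $y$ for each extension $uy\in a$,
- an edge $xy$ for each extension $xuy\in a$.

It is a nonempty subgraph of a 4-cycle, with no isolated vertices and at most one diagonal. In particular it is a forest.

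Call a nonempty word $u$ *critical* if one of the following holds:

- **(C1)** some link $\Lambda_a(u)$ is disconnected;
- **(C2)** two routes cross at $u$;
- **(C3)** two routes $a,b$ contain $u$, and $\Lambda_a(u)$ and $\Lambda_b(u)$ have no common vertex.

**Proposition 6.** *There are $O(m^3n^2)$ critical words.*

*Proof.* A *fork* of $a$ is a nonempty word with two right extensions in $a$. A nonempty suffix of a fork is a fork. At most one left extension of a fork is a fork, since otherwise $a$ contains both diagonals. So the forks of $a$ with a given last edge form a finite *chain*, each member being a suffix of the next. Each route has at most $2n$ chains.

**Words of type (C1).** If $\Lambda_a(u)$ is disconnected, it consists of the two straight edges. Then $u$ is the longest member of a chain of $a$. This gives at most $2n$ words for each $a$.

Now fix distinct routes $a,b$. It suffices to show that they give $O(mn^2)$ words of types (C2) and (C3). We count words up to reversal, which costs a factor of two.

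**Words of type (C2).** Suppose $a,b$ cross at $u$. If neither contains a straight extension of $u$, then their links are disjoint, and $u$ is counted under (C3) below. Otherwise there are three cases. In each, we denote the straight extensions by $xuy$ and $x'uy'$.

*Case 1: some straight extension lies in exactly one of the two routes.* Say $xuy\in a$ and $xuy\notin b$. Reversing $u$ if necessary, assume that the diagonal in $a$ is $xuy'$. Then $xu$ is a fork of $a$. Also $xu\notin b$, because $b$ contains neither $xuy$ nor $xuy'$. So $u$ is the longest member of its $a$-chain that lies in $b$. There are $O(n)$ such words.

*Case 2: both routes contain both straight extensions.* Then $u$ is a fork of both routes. One of the two chains continues with $xu$ and the other with $x'u$. So $u$ is the longest common member of the two chains with its last edge. There are $O(n)$ such words.

*Case 3: both routes contain $xuy$, and neither contains $x'uy'$.* Reversing $u$ if necessary, we have
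$$xuy,\ xuy'\in a,\qquad xuy,\ x'uy\in b,\qquad x'u\notin a,\qquad uy'\notin b. \tag{$*$}$$
Let $u_1,\dots,u_k$ be the words of this kind with a given first edge and a given last edge, in order of length. We claim that $k\le m+3$. This gives $O(mn^2)$ words in Case 3.

Each $u_i$ is a fork of $a$, and its reverse is a fork of $b$. So $u_i$ is both a proper suffix and a proper prefix of $u_j$ whenever $i<j$. By $(*)$, each $u_i$ has exactly one left extension and one right extension common to $a$ and $b$. It follows that the edges $x,y,x',y'$ are the same for all $i$.

Assume $k\ge2$. Choose $i<k$ minimizing $q=|u_{i+1}|-|u_i|$, and put $r=|u_i|$. Then
$$|u_k|>(k-1)q.$$
The word $u_{i+1}$ has period $q$ and is longer than $q$. Its periodic extension therefore has no backtracking. It lifts to a line $\ell$ on which $u_{i+1}$ occupies $[0,r+q]$, and a deck transformation $g$ translates $\ell$ by $q$.

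We first check that $\ell$ is an axis. The word $u_{i+1}$ lies in both routes and contains $u_i$ at $[0,r]$ and at $[q,r+q]$. Hence the edge of $\ell$ after $r$ is a lift of $y$, and the edge before $q$ is a lift of $x$. By periodicity, the edges leaving $\ell$ at $0$, $r$ and $r+q$ are lifts of $x'$, $y'$ and $y'$. Both $x'u_iy'$ and $x'u_{i+1}y'$ are straight, so these three edges lie on one side, say the top. Since $g$ maps the second to the third, $g$ preserves sides.

Next we show that the lift of $u_k$ beginning with $[0,r+q]$ stays on $\ell$. Suppose it leaves at a position $e\ge r+q$.

- Since $x'u_k\in b$, a lift of $b$ has run $[0,e]$, with a top exit at $0$. By Lemma 5(1), the edge leaving $\ell$ at $e$ is on the bottom.
- Since $u_k\in a$, a lift $\alpha$ of $a$ runs along $[0,e]$ and exits at $e$. By Lemma 5(1) it traverses $\ell$, and $t(\alpha)>q$.
- Since $u_{i+1}y'\in a$, a lift $\alpha'$ of $a$ runs along $[0,r+q]$ and exits on the top at $r+q$. It also traverses $\ell$, and $t(\alpha')<-q$.

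This contradicts Lemma 5(2). So $u_k$ lies along $\ell$, and Lemma 5(3) gives $(k-1)q<|u_k|\le(m+3)q$. The claim follows.

**Words of type (C3).** Let $c_L$ be the number of words of length $L$ common to $a$ and $b$, up to reversal. It is finite, and it is zero for large $L$. For a common word $u$ put $I(u)=\Lambda_a(u)\cap\Lambda_b(u)$.

No nonempty word is its own reverse. So the graphs $I(u)$ with $|u|=L$ have $2c_{L+1}$ vertices and $c_{L+2}$ edges in total. Writing $\chi$ for Euler characteristic, we obtain
$$\sum_u\bigl(\chi(I(u))-1\bigr)=\sum_{L\ge1}(2c_{L+1}-c_{L+2}-c_L)=c_2-c_1\ge-n .$$
An empty $I(u)$ contributes $-1$, a tree contributes $0$, and a disconnected forest contributes at most $3$. So the number of empty $I(u)$ is at most $n+3d$, where $d$ is the number of disconnected ones.

Two subtrees of a forest have connected or empty intersection. Thus, if $I(u)$ is disconnected, either one of the two links is disconnected or their union is the whole 4-cycle. These words were counted under (C1) and in Cases 1 and 2. Hence $d=O(n)$, and the pair $a,b$ gives $O(n)$ words of type (C3). ∎

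## 5. Shortening the tower

Let $B=O(m^3n^2)$ be the number of critical words.

### The tower

For $L\ge0$ define a graph $G_L$. Its vertices are the words of length $L$ occurring in the system, and its edges are those of length $L+1$, all up to reversal. An edge joins its prefix to its suffix. The words occurring in $a$ form a connected subgraph $G_L(a)$.

The graph $G_0$ is the used part of $\Gamma$ with its rays, so it is a ribbon graph. For $L\ge1$ we thicken $G_L$ as follows.

- The disc of a vertex $u$ is a horizontal strip around a lift of $u$.
- The bands of the left extensions of $u$ are attached at its left end, and those of the right extensions at its right end. Their top-to-bottom order is the one in the universal cover.
- The band of an edge $w$ matches the top sides of its prefix and suffix as they are matched along $w$.

Call the resulting surface $\Sigma_L$. Each $G_L$ is a finite graph with $2m$ rays attached. We cut the rays far out and regard their ends as terminals.

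There is a natural immersion
$$\pi_L:\Sigma_{L+1}\to\Sigma_L .$$
Place the vertex $w$ of $G_{L+1}$ in the middle of the band $w$ of $\Sigma_L$. Draw the edge $xuy$ from the middle of the band $xu$, through the disc $u$, to the middle of the band $uy$. This drawing respects the top-to-bottom orders, so it thickens to an immersion. We adjust it along the rays to send terminals to terminals, and use it to pull back their local orientations.

Cutting $\Sigma_L$ along all cocores gives a disc $D_u$ for each vertex $u$. For $L\ge 1$, the part of $G_{L+1}$ drawn in $D_u$ is the graph
$$\Lambda(u)=\bigcup_{a\,:\,u\in a}\Lambda_a(u).$$
Its vertices lie on $\partial D_u$ and its edges are chords. Two chords cross only if they are the two diagonals. For $L=0$ no chords cross, since degrees are at most three. We obtain:

**(T1)** $\pi_L$ maps $G_{L+1}(a)$ into the thickening of $G_L(a)$.

**(T2)** If $a,b$ do not cross, including when $a=b$, then $\pi_L$ embeds the thickening of $G_{L+1}(a)\cup G_{L+1}(b)$.

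Call $L$ *regular* if $L\ge1$ and no critical word has length $L$. Let $N_L(a)$ be a thin regular neighbourhood of $G_L(a)$ in $\Sigma_L$, meeting the boundary only in small intervals at its two terminals.

**(T3)** If $L$ is regular, then $\pi_L$ is an embedding isotopic to a homeomorphism. This homeomorphism takes each $N_{L+1}(a)$ to $N_L(a)$, up to isotopy fixing the terminals.

To see this, let $|u|=L$. The links $\Lambda_a(u)$ are connected and meet pairwise, and their union has at most one diagonal. So $\Lambda(u)$ is an embedded tree in $D_u$ that reaches every cocore on $\partial D_u$. Hence $\Sigma_L$ is a regular neighbourhood of the embedded graph $\pi_L(G_{L+1})$. The same argument with the trees $\Lambda_a(u)$ shows that the thickening of $G_L(a)$ is a regular neighbourhood of $\pi_L(G_{L+1}(a))$.

A *branch* of $G_L$ is a maximal path whose interior vertices have degree two. Every component of $G_L$ has a terminal, so cutting one cocore in each branch cuts $\Sigma_L$ into discs.

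**Lemma 7.** *Every $G_L$ has at most $K:=4n+2B+m=n^{O(1)}$ branches.*

*Proof.* This is clear for $L=0$. For $L\ge1$, let $f_L$ count the directed words of length $L$ with two right extensions in the system. Then $f_1\le2n$. Every word counted by $f_{L+1}$ is a left extension of a word $u$ counted by $f_L$. If both left extensions of $u$ are counted, then $\Lambda(u)$ is a 4-cycle and $u$ is critical. Thus $f_L\le2n+B$ for all $L$.

The graph $G_L$ has $2m$ terminals, maximum degree at most four, and at most $f_L$ vertices of degree above two. So it has at most $2f_L+m$ branches. ∎

### Models

A *model at level $L$* is a system $(\hat a)_{a\in\mathcal A}$ in $G_L$ such that:

- $\hat a$ lies in $G_L(a)$, joins its two terminals, and has the sign of $a$;
- if $a,b$ do not cross, then $\hat a,\hat b$ do not cross.

Its *size* is the largest number of branches traversed by one of its routes, counted with multiplicity. A model at level $0$ of size $s$ gives a rerouting of $\mathcal A$ with routes of length at most $ns$.

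**Lemma 8.** *A model of size $s$ at level $L+1$ gives a model of size at most $2Ks$ at level $L$.*

*Proof.* Apply $\pi_L$ and remove backtracking. Immersions preserve signs, and (T1) keeps each route in its subgraph.

Suppose $a,b$ do not cross. By (R1) and (R2), we can draw $\hat a,\hat b$ as disjoint simple arcs in the thickening of $G_{L+1}(a)\cup G_{L+1}(b)$. By (T2), their images are disjoint simple arcs. The same argument for a single route shows that each image is simple.

For the size, select one edge $w$ in each branch of $G_L$. A branch of $G_{L+1}$ visits the vertex $w$ at most twice. Its image therefore meets the selected cocores at most $2K$ times. ∎

The next lemma passes any number of regular levels at a polynomial total cost.

**Lemma 9.** *Suppose that $L,L+1,\dots,L'-1$ are all regular. A model of size $s$ at level $L'$ gives a model of size $O((mK)^4s)$ at level $L$.*

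*Proof.* Use (T3) to identify $\Sigma_{L'}$ with $\Sigma=\Sigma_L$. For each $a$, the subsurfaces $N_{L'}(a)$ and $N_L(a)$ are isotopic, and we may take them to agree on $\partial\Sigma$.

Let $X$ consist of one cocore from each branch of $G_L$, and let $X'$ consist of one from each branch of $G_{L'}$. Each family has at most $K$ arcs and cuts $\Sigma$ into discs. After an isotopy, $X$ and $X'$ are transverse and form no bigon. They may still cross very many times.

*Step 1: position the subsurfaces.* For each $a$ separately, choose $N_a$ isotopic to $N_L(a)$ so that its frontier $C_a$ minimizes $|C_a\cap X|+|C_a\cap X'|$.

Then $C_a$ forms no bigon with either family. Otherwise take an innermost such bigon, say with $X$. Every arc of $X'$ inside it joins its two sides, since the bigon is innermost and $X,X'$ form no bigon. Pushing $C_a$ across it would reduce the sum.

So $C_a$ is in minimal position with both families. The frontier of $N_L(a)$ meets each arc of $X$ at most twice, and the frontier of $N_{L'}(a)$ meets each arc of $X'$ at most twice. Therefore
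$$|C_a\cap X|\le2K,\qquad |C_a\cap X'|\le2K .$$

*Step 2: untangle in the complement.* Put everything in general position. Let $U$ be a thin open regular neighbourhood of $\bigcup_a C_a$ that misses $X\cap X'$. In the compact surface $\Sigma\setminus U$, each of $X,X'$ becomes a family of at most $K+2mK$ disjoint arcs.

Apply Theorem A in each component of $\Sigma\setminus U$, and extend by the identity on $U$. The bound in Theorem A is independent of the topology of these components, so intersections among the $C_a$ do not matter. We obtain a homeomorphism $\varphi$ of $\Sigma$ that fixes $\partial\Sigma$ pointwise and satisfies
$$Q:=|X\cap\varphi(X')|=O((mK)^4).$$
It preserves every $N_a$, since each component of $\Sigma\setminus U$ lies either inside or outside $N_a$.

*Step 3: move the model.* Each $\hat a$ is homotopic into $N_a$, and hence so is $\varphi(\hat a)$. The route of $\varphi(\hat a)$ in $G_L$ therefore lies in $G_L(a)$. The homeomorphism preserves terminals, signs, simplicity and noncrossing, so these routes form a model at level $L$.

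Represent $\varphi(\hat a)$ by a path crossing $\varphi(X')$ at most $s$ times. It consists of at most $s+1$ pieces, each in a disc obtained by cutting along $\varphi(X')$. In these discs, $X$ forms at most $Q+K$ disjoint chords. Each piece can be homotoped within its disc to cross each chord at most once. So the new model has size at most $(s+1)(Q+K)$. ∎

**Proof of Theorem 4.** Take $L$ larger than the length of every route in $\Gamma$. Every word of length $L$ in the system contains a ray edge, and so occurs only once. Thus $G_L$ is a disjoint union of $m$ paths. Their images in $\Sigma_0$ are homotopic to the original routes, so they have the right signs and form a model of size one.

Descend to level $0$. Use Lemma 8 at each of the at most $B+1$ nonregular levels, and Lemma 9 on each of the at most $B+1$ maximal intervals of regular levels. Each use multiplies the size by $n^{O(1)}$. The resulting rerouting has routes of length $n^{O(B+1)}=n^{O(m^3n^2)}$. ∎

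## 6. Drawings and string graphs

Isolated vertices play no role, and we discard them.

### Proof of Theorem 1

If the Euler genus of $S$ exceeds $2m$, then $H$ embeds in $S$, using one handle per edge. So assume that it is at most $2m$.

Take a weak realization with simple edges, and remove a small open disc around each vertex. The remaining surface $F$ has $-\chi(F)\le4m$. The edges become $m$ simple arcs with distinct endpoints on $\partial F$.

Choose a spine of $F$ whose leaves are these $2m$ endpoints and whose other vertices have degree three. This is a ribbon graph $\Gamma$ with
$$n=4m-3\chi(F)\le16m$$
edges. Apply Theorem 4, draw the resulting system by (R1), and restore the discs. Disjoint edges remain disjoint, and the number of crossings is $2^{O(m^5\log m)}$.

For a string graph $G$ we use the standard reduction. Let $H$ be the incidence graph of $G$, with an edge $(v,e)$ whenever $v$ is an end of $e$. Allow $(v,e)$ and $(w,f)$ to cross exactly when $v=w$ or $vw\in E(G)$.

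A string representation of $G$ gives a weak realization of $H$: draw the edges $(v,e)$ in a small neighbourhood of the string $v$.

Conversely, take a weak realization with $k$ crossings. The union of the edges at $v$ contains a tree reaching $v$ and all the points $e$ incident with $v$. Let the string $v$ follow the boundary of a thin neighbourhood of this tree. These strings represent $G$ with $O(k+|E(G)|)$ crossings. Since $H$ has $2|E(G)|$ edges, the bound follows. ∎

### Proof of Theorem 2

**Membership in NP.** By the reduction above it suffices to treat weak realizability. We may again assume that the Euler genus is at most $2m$.

The first part of the certificate is a ribbon graph $\Gamma$ as above, with its terminals labelled by the edge ends of $H$. The verifier checks that the boundary components correspond to the vertices of $H$, that each carries the correct terminals, and that capping them gives $S$.

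The second part consists of normal coordinates, as in [SSS03]. Call $z\in\mathbb N^{E(\Gamma)}$ *admissible* if, at each trivalent vertex, the three incident values have even sum and satisfy the triangle inequalities. Such a vector determines a family of disjoint curves. Put $z(e)$ parallel strands in the band $e$, and join them in each trivalent disc in the unique noncrossing way without U-turns. Every family of disjoint simple arcs between terminals is isotopic to one of this form.

For each edge $a$ of $H$, the certificate gives an admissible vector $z_a$ in binary. The verifier checks that:

1. $z_a$ describes a single arc, joining the two terminals of $a$;
2. for every pair $\{a,b\}\notin R$ of distinct edges, the family described by $z_a+z_b$ has exactly two components, with vectors $z_a$ and $z_b$.

Number the strands band by band. Their connections are then given by $O(n)$ interval isometries, so Theorem B performs both checks in polynomial time.

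If the checks succeed, the routes are simple and no forbidden pair crosses. Then (R1) gives a weak realization. Conversely, if a weak realization exists, Theorem 4 supplies valid vectors whose entries have $O(m^5\log m)$ bits.

**Hardness on a fixed surface $S$.** Let $J$ be the graph of a simplicial triangulation of $S$. Any embedding of $J$ in $S$ has at most $2|E(J)|/3$ faces. By Euler's formula, the Euler characteristics of these faces sum to $2|E(J)|/3$. So all faces are discs.

Let $J^*$ be obtained by subdividing every edge of $J$ once. It is a string graph on $S$. Every neighbourhood of a string representation of $J^*$ contains an embedding of $J$. Hence, in a representation of the disjoint union $G\sqcup J^*$, the strings of $G$ lie in disjoint open discs.

It follows that $G\sqcup J^*$ is a string graph on $S$ if and only if $G$ is a string graph in the plane. The planar problem is NP-hard [Kr]. Hardness of weak realizability follows from the reduction above. ∎

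## 7. Quadratic equations

**Proof of Theorem 3.** Write the equations as $W_j=1$. If a variable occurs only once, delete its equation and solve for that variable at the end. Repeating this increases the length bound by a factor of at most $N^N$. So assume that each variable occurs exactly twice.

Take a disc for each equation and write $W_j$ around its boundary. Join the two occurrences of each variable by a band that matches their directions. At each constant letter, attach a pendant edge ending in a terminal. Adding unused pendant edges and splitting vertices gives a ribbon graph $\Gamma$ with degrees one and three and $O(N)$ edges.

A *diagram* is a family of simple arcs in $\Sigma(\Gamma)$ that pairs up the constant letters and satisfies two conditions:

- each arc is labelled by a generator and has a transverse orientation, both agreeing with the letters at its ends;
- arcs that meet have distinct commuting labels.

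A word is trivial in $A(\Delta)$ exactly when, written around a disc, it bounds such a diagram. This is the dual form of van Kampen's lemma; see [CW].

Given a solution, substitute it into the equations and fill each disc with a diagram. Join the arcs across the bands by parallel strands and discard closed curves. This gives a diagram in $\Sigma(\Gamma)$. Conversely, given a diagram, reading its signed labels along the cocore of each variable band gives a solution.

For a fixed pairing of the letters, whether an arc has the required transverse orientation depends only on its sign. So a rerouting of a diagram, drawn by (R1), is again a diagram. Theorem 4 now gives a solution of length $2^{O(N^5\log N)}$.

For NP membership, guess the pairing and the normal coordinates of its arcs. Check the labels, and check the required disjointness as in Section 6. The sign of each arc is determined by the parity of its total weight on the twisted bands.

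Finally, a nonabelian $A(\Delta)$ retracts onto the free group generated by two nonadjacent vertices. An equation with constants in that free group is solvable there if and only if it is solvable in $A(\Delta)$. NP-hardness follows from [KLMT]. ∎

## 8. What remains open

Adding $J^*$ to the examples of [KM] shows that exponentially many crossings are necessary on every fixed surface. So a single exponential is the correct type of bound, but we do not know whether the exponent in Theorem 1 can be made $O(m)$, as it is in the plane. Our method does not settle quadratic equations in free monoids, because the homeomorphism in Lemma 9 can introduce cancellation.

## References

- **[AHT]** I. Agol, J. Hass, W. Thurston, The computational complexity of knot genus and spanning area, *Trans. Amer. Math. Soc.* 358 (2006).
- **[Ca]** J. Cassaigne, Complexité et facteurs spéciaux, *Bull. Belg. Math. Soc.* 4 (1997).
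- **[CW]** J. Crisp, B. Wiest, Embeddings of graph braid and surface groups in right-angled Artin groups and braid groups, *Algebr. Geom. Topol.* 4 (2004).
- **[DK]** V. Diekert, M. Kufleitner, A remark about quadratic trace equations, *Developments in Language Theory* (2002).
- **[DL]** V. Diekert, M. Lohrey, Word equations over graph products, *Internat. J. Algebra Comput.* 18 (2008).
- **[DM]** V. Diekert, A. Muscholl, Solvability of equations in graph groups is decidable, *Internat. J. Algebra Comput.* 16 (2006).
- **[Ka]** N. Karol, String graphs: product structure and localised representations, arXiv:2511.15156.
- **[KLMT]** O. Kharlampovich, I. Lysënok, A. Myasnikov, N. Touikan, Quadratic equations over free groups are NP-complete, arXiv:0802.3839.
- **[KM]** J. Kratochvíl, J. Matoušek, String graphs requiring exponential representations, *J. Combin. Theory Ser. B* 53 (1991).
- **[KMTV]** O. Kharlampovich, A. Mohajeri, A. Taam, A. Vdovina, Quadratic equations in hyperbolic groups are NP-complete, arXiv:1306.0941.
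- **[Kr]** J. Kratochvíl, String graphs II: Recognizing string graphs is NP-hard, *J. Combin. Theory Ser. B* 52 (1991).
- **[KSSS]** J. Kynčl, M. Schaefer, E. Sedgwick, D. Štefankovič, Spiraling and folding: the topological view, arXiv:2206.07849.
- **[Mi]** P. Minc, On simplicial maps and chainable continua, *Topology Appl.* 57 (1994).
- **[MSTW]** J. Matoušek, E. Sedgwick, M. Tancer, U. Wagner, Untangling two systems of noncrossing curves, *Israel J. Math.* 212 (2016); arXiv:1302.6475.
- **[PT]** J. Pach, G. Tóth, Recognizing string graphs is decidable, *Discrete Comput. Geom.* 28 (2002).
- **[Ra]** G. Rauzy, Suites à termes dans un alphabet fini, *Sém. Théorie des Nombres de Bordeaux* (1982–83).
- **[SS]** M. Schaefer, D. Štefankovič, Decidability of string graphs, *J. Comput. System Sci.* 68 (2004).
- **[SSS03]** M. Schaefer, E. Sedgwick, D. Štefankovič, Recognizing string graphs in NP, *J. Comput. System Sci.* 67 (2003).
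- **[SSS11]** M. Schaefer, E. Sedgwick, D. Štefankovič, Spiraling and folding: the word view, *Algorithmica* 60 (2011).
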